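\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\CL}{\mathrm{CL}}

\title[Distortion in residually free groups]{Finitely presented subgroups of residually free groups are polynomially distorted}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Residually free groups, distortion, conjugator length}
\subjclass[2020]{20F65 (20F10, 20F18, 20F69)}

\begin{document}

\begin{abstract}
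We prove that a finitely presented subgroup of a direct product of $r\geq 3$ limit groups has distortion at most $n^{r-2}$, and that this bound is attained for every $r$. For finitely presented full subdirect products of free groups we determine the distortion up to a logarithmic factor: it is $n^{\alpha}$ for a rational number $\alpha$, which can be read off from a nilpotent quotient and need not be an integer. We deduce that every finitely presented residually free group has polynomially bounded conjugator length, and we show that there is no uniform bound on the degree.
\end{abstract}

\maketitle

\section{Introduction}

Finitely generated residually free groups are the finitely generated subgroups of direct products of limit groups \cite{BMR}. Their algorithmic behaviour depends strongly on finite presentability. Already $F_2\times F_2$ has finitely generated subgroups with unsolvable membership and conjugacy problems \cite{Mih,Mil}. In contrast, membership in a finitely presented subgroup of a residually free group is decidable \cite{BW,BHMS}, and so is conjugacy in a finitely presented residually free group \cite{BHMS}.

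Each of these two problems has a geometric invariant attached to it. The \emph{distortion} of a finitely generated subgroup $G$ of a finitely generated group $D$ is
\[
\Dist_G^D(n)=\max\{|g|_G : g\in G,\ |g|_D\leq n\}.
\]
The \emph{conjugator length function} $\CL_G(n)$ is the least $m$ such that any two conjugate elements of $G$ of total length at most $n$ are conjugate by an element of length at most $m$.

For finitely generated subgroups of $F_2\times F_2$, every Dehn function occurs as a distortion function \cite{OS}, and conjugator length can be very large as well \cite{Bri}. In the finitely presented case the decidability results above give recursive bounds on both invariants, but good estimates have been available only for special families. Dison proved that a subgroup of type $\mathcal F_{r-1}$ in a product of $r$ limit groups is at most quadratically distorted \cite[Section 12.3]{Dis}. Bridson, Riley and Sale showed that Stallings' group has quadratic conjugator length \cite{BRS}. These groups are essentially kernels of maps to abelian groups, whereas the general case involves nilpotent quotients of arbitrarily large class \cite{BHMS}.

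Dison's work leaves open the following question, which is the counterpart for distortion of his questions on Dehn functions (for these see \cite{LT,ABILM}).

\begin{question}[cf.\ \cite{Dis}]\label{qn}
Is every finitely presented subgroup of a direct product of limit groups polynomially distorted? If so, can the degree be bounded uniformly?
\end{question}

We answer both parts by finding the optimal degree for each number of factors.

\begin{theorem}\label{thmA}
Let $D$ be a direct product of $r\geq 3$ limit groups. Every finitely presented subgroup $G\leq D$ satisfies $\Dist_G^D(n)\preccurlyeq n^{r-2}$. For every $r\geq 3$ this bound is attained by a finitely presented subgroup of a product of $r$ copies of $F_2$.
\end{theorem}

\begin{corollary}
For every finitely generated residually free group $R$ there is an integer $e$ such that all finitely presented subgroups of $R$ have distortion $\preccurlyeq n^e$. No single $e$ works for all $R$.
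\end{corollary}

When the factors are free we can compute the exponent of each individual subgroup.

\begin{theorem}\label{thmB}
Let $G$ be a finitely presented full subdirect product in a direct product $D$ of $r\geq 3$ finitely generated non-abelian free groups. There is a rational number $\alpha\in[1,r-2]$ such that
\[
n^{\alpha}\preccurlyeq \Dist_G^D(n)\preccurlyeq n^{\alpha}\log n .
\]
Every $\alpha\in\{1,\frac32,2,\frac52,\dots\}$ occurs for some $r$ and $G$.
\end{theorem}

The number $\alpha$ is the distortion exponent of an explicit pair of nilpotent groups; see Theorem \ref{thmExplicit}. Theorem \ref{thmA} also gives us control of conjugators.

\begin{theorem}\label{thmC}
Every finitely presented residually free group has polynomially bounded conjugator length function. For every $r\geq 4$ there is a finitely presented subgroup $G$ of a product of $r$ copies of $F_2$ with $\CL_G(n)\succcurlyeq n^{r-2}$.
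\end{theorem}

The main step concerns the $(r-1)$-th term of the lower central series of a free factor, which lies in $G$ after passing to finite index subgroups. An element of length $n$ in this term can have area of order $n^{r-1}$ in the corresponding nilpotent quotient. We show that its length in $G$ is nevertheless $O(n\log n)$. To do so we combine two known devices. The first is the use of iterated commutators to isolate one factor \cite[Proposition 3.2]{BHMS}, together with the observation of Llosa Isenrich and Tessera \cite[Section 4]{LT} that such commutators are short in $G$. The second is Young's method of approximating a loop in a nilpotent group at all scales \cite{You}. Our examples are modifications of the groups in \cite[Section 4]{BHMS}.

Theorem \ref{thmB} raises two questions that we do not settle.

\begin{question}
Can the factor $\log n$ in Theorem \ref{thmB} be removed?
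\end{question}

\begin{question}
Does every rational number $\alpha\geq 1$ occur?
\end{question}

\section{Background}

We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$ that depends only on the groups and on choices fixed in advance. For non-decreasing functions we write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn)+Cn+C$ for some $C$, and $f\asymp g$ if $f\preccurlyeq g\preccurlyeq f$. Up to $\asymp$, distortion does not depend on the generating sets and does not change when the two groups are replaced by finite index subgroups.

Our conventions are $[x,y]=xyx^{-1}y^{-1}$ and $[x_1,\dots,x_k]=[x_1,[x_2,\dots,x_k]]$. The $k$-th term $\gamma_k(\Gamma)$ of the lower central series is generated by the commutators $[x_1,\dots,x_k]$ with $x_j\in\Gamma$.

Limit groups are the finitely generated fully residually free groups. They are finitely presented and torsion-free, and we will use the following facts about a limit group $\Gamma$.
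\begin{enumerate}
\item[(L1)] Finitely generated subgroups of $\Gamma$ are limit groups. They are virtual retracts \cite{Wil}, and hence undistorted.
\item[(L2)] The centraliser of a non-trivial element is a finitely generated maximal abelian subgroup. The non-cyclic maximal abelian subgroups form finitely many conjugacy classes \cite{Sel}.
\item[(L3)] $\Gamma$ acts properly and cocompactly on a CAT(0) space \cite{AB}.
\item[(L4)] $\CL_\Gamma(n)\lesssim n$. Indeed, $\Gamma$ is hyperbolic relative to abelian subgroups \cite{Dah}, and such groups have linear conjugator length \cite{AS}.
\end{enumerate}

\begin{definition}
Let $D=\Gamma_1\times\dots\times\Gamma_r$, with projections $p_i$ and inclusions $\iota_i\colon\Gamma_i\to D$. A subgroup $G\leq D$ is \emph{subdirect} if $p_i(G)=\Gamma_i$ for all $i$, and \emph{full} if it meets every $\iota_i(\Gamma_i)$ non-trivially. It is \emph{VSP} if its image in $\Gamma_i\times\Gamma_j$ has finite index for all $i\neq j$. For $r\geq 3$ we call $G$ \emph{normalised} if it is subdirect, VSP, and contains $\prod_i\gamma_{r-1}(\Gamma_i)$.
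\end{definition}

\begin{theorem}[{\cite[Theorems A and D]{BHMS}}]\label{thmBHMS}
A VSP subgroup of a direct product of finitely presented groups is finitely presented. A finitely presented full subdirect product of non-abelian limit groups is VSP.
\end{theorem}

The next lemma is essentially \cite[Proposition 3.2]{BHMS}.

\begin{lemma}\label{lemNormalise}
Let $r\geq 2$, let $G\leq\Gamma_1\times\dots\times\Gamma_r$ be VSP and put $\Lambda_i=\bigcap_{j\neq i}p_i(G\cap\ker p_j)$. Then $\Lambda_i$ has finite index in $\Gamma_i$ and $\iota_i(\gamma_{r-1}(\Lambda_i))\leq G$. If $r\geq 3$, then $G_0=G\cap\prod_i\Lambda_i$ is normalised in $\prod_i p_i(G_0)$, and this product has finite index in $\prod_i\Gamma_i$.
\end{lemma}

\begin{proof}
Each $p_i(G\cap\ker p_j)$ has finite index because $G$ is VSP. List the indices other than $i$ as $j_1,\dots,j_{r-1}$. Given $u_1,\dots,u_{r-1}\in\Lambda_i$, choose $x_l\in G$ with $p_i(x_l)=u_l$ and $p_{j_l}(x_l)=1$. A commutator with a trivial entry is trivial, so
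\begin{equation}\label{eqComm}
[x_1,\dots,x_{r-1}]=\iota_i([u_1,\dots,u_{r-1}]).
\end{equation}
The last assertion holds because $G_0$ has finite index in $G$ and $p_i(G_0)\leq\Lambda_i$.
\end{proof}

\begin{lemma}\label{lemReduce}
Let $G$ be a finitely presented subgroup of a product $D$ of $r$ limit groups. There are a product $D'$ of $s\leq r$ limit groups, a finitely generated free abelian group $A$, and homomorphisms $\pi\colon G\to D'$ and $\psi\colon G\to A$ such that:
\begin{enumerate}
\item $(\pi,\psi)$ is injective;
\item $\pi(G)$ is subdirect and VSP;
\item $|\pi(g)|_{D'}+|\psi(g)|_A\lesssim|g|_D$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (L1) we may replace each factor by $p_i(G)$. Let $A$ be the product of the abelian factors, and let $G'$ be the image of $G$ in the product of the others. The kernel of $G\to G'$ embeds in $A$, so it is finitely generated and $G'$ is finitely presented. If $G'$ meets a factor trivially, deleting that factor is injective on $G'$. After finitely many such deletions $G'$ is full, and Theorem \ref{thmBHMS} applies.
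\end{proof}

We now turn to nilpotent groups. Let $F$ be free with finite basis $X$ and let $N=F/\gamma_k(F)$, where $k\geq 2$. For an integer $d\geq 2$ let $\varphi$ be the endomorphism of $F$ with $\varphi(a)=a^d$ for $a\in X$. We use the same letter for the induced endomorphism of $N$.

\begin{lemma}\label{lemCarnot}
The following estimates hold uniformly in $j\geq 0$ and $g\in N$.
\begin{enumerate}
\item $d^j|g|_N\lesssim|\varphi^j(g)|_N$. In particular $\varphi$ is injective on $N$.
\item The distance from $g$ to $\varphi^j(N)$ is $\lesssim d^j$.
\item If $g\in\gamma_l(N)$, then its image in $\gamma_l(N)/\gamma_{l+1}(N)$ has length $\lesssim|g|_N^l$.
\item For a fixed $z\in\gamma_l(N)$ we have $|z^M|_N\lesssim|M|^{1/l}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $N$ is a cocompact lattice in a free nilpotent Lie group, and its word metric is bi-Lipschitz equivalent to the restriction of a Carnot--Carath\'eodory metric. The map $\varphi$ extends to the dilation that multiplies this metric by $d$. This gives (1) and (2). The distance from $1$ to $\exp(Y)$ is comparable to $\max_l\|Y_l\|^{1/l}$, where the $Y_l$ are the homogeneous components of $Y$. This gives (3) and (4).
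\end{proof}

For a non-zero element $Y$ of a nilpotent Lie algebra $\mathfrak n$, let $\nu_{\mathfrak n}(Y)$ be the largest $l$ with $Y\in\gamma_l(\mathfrak n)$.

\begin{theorem}[Osin \cite{Osi}]\label{thmOsin}
Let $H$ be a non-trivial subgroup of a finitely generated torsion-free nilpotent group $N$, and let $\mathfrak h\leq\mathfrak n$ be the rational Mal'cev Lie algebras of $H$ and $N$. Then
\[
\Dist_H^N(n)\asymp n^{\alpha},\qquad \alpha=\max_{0\neq Y\in\mathfrak h}\frac{\nu_{\mathfrak n}(Y)}{\nu_{\mathfrak h}(Y)} .
\]
\end{theorem}

In particular, all subgroups of finitely generated virtually nilpotent groups are polynomially distorted.

\section{Short words for deep commutators}

In this section $r\geq 3$ and $G$ is a normalised subgroup of a product of $r$ finitely generated free groups. It is finitely generated by Theorem \ref{thmBHMS}. Fix an index $i$, let $F$ be the $i$-th factor and let $X$ be a basis of $F$. Put $\iota=\iota_i$, $k=r-1$ and $N=F/\gamma_k(F)$. We will bound $|\iota(w)|_G$ for $w\in\gamma_k(F)$.

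Since $G$ is VSP, there is $d\geq 2$ such that for every $a\in X$ and every $j\neq i$ some element $x_{a,j}\in G$ has $i$-th coordinate $a^d$ and trivial $j$-th coordinate. Let $\varphi$ be the endomorphism of $F$ associated with this $d$. The first part of the next lemma is a form of the estimate in \cite[Section 4]{LT}.

\begin{lemma}\label{lemShort}
\begin{enumerate}
\item For $u_1,\dots,u_k\in\varphi(F)$ we have $|\iota([u_1,\dots,u_k])|_G\lesssim\sum_l|u_l|_F$.
\item For each $w\in\gamma_k(F)$ there is $C_w$ with $|\iota(\varphi^j(w))|_G\leq C_wd^j$ for all $j\geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\varphi(F)$ is free on the elements $a^d$. For $j\neq i$ define $s_j\colon\varphi(F)\to G$ by $s_j(a^d)=x_{a,j}$. Then $|s_j(u)|_G\lesssim|u|_F$, and (1) follows from \eqref{eqComm} with $x_l=s_{j_l}(u_l)$.

For (2), write $w$ as a product of $k$-fold commutators and their inverses. If $j\geq 1$, then $\varphi^j$ maps their entries to elements of $\varphi(F)$ of length $O(d^j)$, so (1) applies. For $j=0$ we only need that $\iota(w)\in G$.
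\end{proof}

We will insert many such elements along a word. The following lemma shows that the word is paid for only once, however many insertions there are.

\begin{lemma}\label{lemInsert}
Suppose that $w=v_0c_1v_1\cdots c_mv_m$ in $F$, where $c_l\in\gamma_k(F)$ and $v_0v_1\cdots v_m=1$. Then $|\iota(w)|_G\lesssim\sum_l|v_l|_F+\sum_l|\iota(c_l)|_G$.
\end{lemma}

\begin{proof}
As $F$ is free and $G$ is subdirect, there is a homomorphism $s\colon F\to G$ with $p_i\circ s=\mathrm{id}$. The element $s(v_0)\iota(c_1)s(v_1)\cdots\iota(c_m)s(v_m)$ has $i$-th coordinate $w$. Its other coordinates are those of $s(v_0\cdots v_m)=1$. Hence it equals $\iota(w)$.
\end{proof}

The main result of this section adapts the approximation scheme of \cite{You}. Instead of counting the relations used at each scale, we add up their lengths in $G$.

\begin{proposition}\label{propScales}
Fix $K\geq 1$. Let $w$ be a word of length $n$ in $X^{\pm1}$ that represents an element of $\gamma_k(F)$, and let $g_t\in N$ be the image of its prefix of length $t$. Let
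\[
\{0,1,\dots,n\}=T_0\supseteq T_1\supseteq\dots\supseteq T_m=\{0,n\},\qquad m\geq 1,
\]
be such that $|g_t^{-1}g_{t'}|_N\leq Kd^j$ whenever no element of $T_j$ lies strictly between $t$ and $t'$. Then
\[
|\iota(w)|_G\lesssim\sum_{j=0}^{m-1}d^j\,|T_j| ,
\]
where the implicit constant depends on $K$ but not on $w$, $m$ or the sets $T_j$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemCarnot}(2) there are maps $\rho_j\colon N\to\varphi^j(N)$ that move points by $\lesssim d^j$, with $\rho_0=\mathrm{id}$ and $\rho_j(1)=1$. For $x,y\in\varphi^j(N)$ choose a shortest word $v$ representing $\varphi^{-j}(x^{-1}y)$ in $N$, and put $\sigma_j(x,y)=\varphi^j(v)\in F$. This element represents $x^{-1}y$. By Lemma \ref{lemCarnot}(1), the length of $v$ is bounded whenever $|x^{-1}y|_N\lesssim d^j$.

For $t\in T_j\setminus\{n\}$ let $t'$ be the next element of $T_j$, and define
\[
e_t=\sigma_j(\rho_jg_t,\rho_jg_{t'}),\qquad w_j=\prod_{t\in T_j\setminus\{n\}}e_t ,
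\]
with the product taken in increasing order. Then $w_0=w$. Also $w_m=1$, because $g_0=g_n=1$. It therefore suffices to prove that, for $j<m$,
\begin{equation}\label{eqStep}
|\iota(w_jw_{j+1}^{-1})|_G\lesssim d^j|T_j| .
\end{equation}

Fix $j<m$. For $t\in T_j$ let $t^*$ be the largest element of $T_{j+1}$ with $t^*\leq t$, and put
\[
y_t=\rho_{j+1}(g_{t^*}),\qquad z_t=\sigma_j(\rho_jg_t,y_t),\qquad f_t=\sigma_{j+1}(y_t,y_{t'})\quad(t\neq n).
\]
If $t'\notin T_{j+1}$, then $y_t=y_{t'}$ and $f_t=1$. If $t'\in T_{j+1}$, then $t^*$ and $t'$ are consecutive in $T_{j+1}$. Hence $\prod_tf_t=w_{j+1}$. The hypothesis on $T_j$ and $T_{j+1}$ shows that each of $e_t$, $z_t$ and $f_t$ is the image under $\varphi^j$ of a word of bounded length. The same is then true of
\[
c_t=z_t^{-1}e_tz_{t'}f_t^{-1}.
\]
Both $z_t^{-1}e_tz_{t'}$ and $f_t$ represent $y_t^{-1}y_{t'}$, so $c_t\in\gamma_k(F)$. Since $\varphi$ is injective on $N$, the element $c_t$ is the image under $\varphi^j$ of an element of $\gamma_k(F)$ of bounded length. There are only finitely many of these, so Lemma \ref{lemShort}(2) gives $|\iota(c_t)|_G\lesssim d^j$.

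Finally, $z_0=z_n=1$, so $w_j=\prod_t z_t^{-1}e_tz_{t'}=\prod_tc_tf_t$. Deleting the $c_t$ from $\bigl(\prod_tc_tf_t\bigr)w_{j+1}^{-1}$ leaves the trivial element, and $|w_{j+1}|_F\leq\sum_t|f_t|_F\lesssim d^j|T_j|$. Now \eqref{eqStep} follows from Lemma \ref{lemInsert}.
\end{proof}

\begin{corollary}\label{corKernel}
Fix $y_1,\dots,y_s\in[F,F]$, where $s\geq 0$. Let $w=u\,y_1^{M_1}\cdots y_s^{M_s}$ lie in $\gamma_k(F)$, and suppose that $|u|_F\leq\ell$ and $\sum_l|M_l|\leq M$, with $\ell\geq 2$. Then
\[
|\iota(w)|_G\lesssim \ell\log(\ell+M)+M .
\]
In particular, $|\iota(w)|_G\lesssim n\log n$ for all $w\in\gamma_k(F)$ of length at most $n$, where $n\geq 2$.
\end{corollary}

\begin{proof}
Spell $w$ as in the statement, without cancelling. Let $m$ be least with $d^m\geq\ell+\sqrt M$. For $0<j<m$ let $T_j$ consist of the endpoints of $u$ and of the powers $y_l^{M_l}$, the positions in $u$ that are multiples of $d^j$, and the positions in $y_l^{M_l}$ reached after a multiple of $d^{2j}$ copies of $y_l^{\pm1}$.

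By Lemma \ref{lemCarnot}(4), every subword of $y_l^{\pm q}$ has length $\lesssim\sqrt q$ in $N$. So the hypothesis of Proposition \ref{propScales} holds for $0\leq j\leq m$ with a uniform $K$. Since $|T_j|\lesssim\ell d^{-j}+Md^{-2j}+1$, we obtain $|\iota(w)|_G\lesssim m\ell+M+d^m$, which gives the result.
\end{proof}

With three factors the logarithm can be avoided by a direct argument.

\begin{lemma}\label{lemThree}
Let $P$ be a VSP subgroup of a product of three finitely generated free groups, and define $\Lambda_i$ as in Lemma \ref{lemNormalise}. Then $|\iota_i(w)|_P\lesssim|w|_{\Lambda_i}$ for all $w\in[\Lambda_i,\Lambda_i]$.
\end{lemma}

\begin{proof}
We may take $i=1$. Let $a_1,\dots,a_q$ be a basis of $\Lambda_1$. For $j=2,3$ choose a homomorphism $s_j\colon\Lambda_1\to P$ such that $p_1\circ s_j=\mathrm{id}$ and $p_j\circ s_j$ is trivial. Let $w_l$ be obtained from $w$ by deleting the letters $a_{l+1},\dots,a_q$, so that $w_q=w$ and $w_0=1$. Define $\theta_l\colon\Lambda_1\to P$ by sending $a_t$ to $s_2(a_t)$ for $t<l$, to $s_3(a_l)$ for $t=l$, and to $1$ for $t>l$. The exponent sum of $a_l$ in $w$ is zero, so
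\[
\theta_l(w)=\bigl(w_l,\,1,\,p_3s_2(w_{l-1})\bigr).
\]
Thus $\iota_1(w_lw_{l-1}^{-1})=\theta_l(w)s_2(w_{l-1})^{-1}$ has length $\lesssim|w|_{\Lambda_1}$ in $P$. The product of these elements for $l=q,\dots,1$ is $\iota_1(w)$.
\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

We first prove the general estimates and then construct the examples. For a normalised subgroup $G$ of a product $D$ of $r$ finitely generated free groups we write
\[
c=r-2,\qquad L=\gamma_{c+1}(D),\qquad N=D/L,\qquad H=G/L .
\]
From now on $N$ is thus a product of $r$ free nilpotent groups of class at most $c$.

\begin{theorem}\label{thmExplicit}
Let $G\leq D$ be as above, with $D$ non-trivial, and let $\Dist_H^N(n)\asymp n^\alpha$. Then
\[
n^\alpha\preccurlyeq\Dist_G^D(n)\preccurlyeq n^\alpha\log n .
\]
\end{theorem}

\begin{proof}
An element $h\in H$ with $|h|_N\leq n$ has a preimage $g\in D$ of length at most $n$. This preimage lies in $G$, and $|h|_H\lesssim|g|_G$. This proves the lower bound.

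Conversely, let $g\in G$ with $|g|_D\leq n$. Its image in $H$ has length $\lesssim n^\alpha$, so there is $\hat g\in gL$ with $|\hat g|_G\lesssim n^\alpha$. The coordinates of $g^{-1}\hat g\in L$ have length $\lesssim n^\alpha$. Applying Corollary \ref{corKernel} to each of them gives $|g^{-1}\hat g|_G\lesssim n^\alpha\log n$.
\end{proof}

By Theorem \ref{thmOsin}, $\alpha$ is rational and lies in $[1,c]$. Together with Theorem \ref{thmBHMS} and Lemma \ref{lemNormalise}, this proves the first assertion of Theorem \ref{thmB}.

The upper bound in Theorem \ref{thmA} has no logarithm, and it holds for arbitrary factors.

\begin{theorem}\label{thmVSP}
Let $G$ be a VSP subgroup of a direct product $D$ of $r\geq 3$ finitely generated groups. Then $G$ is finitely generated and $\Dist_G^D(n)\preccurlyeq n^{r-2}$.
\end{theorem}

\begin{proof}
Map a finitely generated free group onto each factor. The preimage of $G$ in the product of these free groups is VSP, hence finitely generated, and its distortion bounds that of $G$ from above. So we may assume that the factors are free.

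Suppose first that $r=3$. It suffices to consider $g\in G_0=G\cap\prod_i\Lambda_i$ with $|g|_D\leq n$. Subgroups of finitely generated abelian groups are undistorted. Hence there is $\hat g\in G_0$ with $|\hat g|_G\lesssim n$ and $g^{-1}\hat g\in\prod_i[\Lambda_i,\Lambda_i]$. Lemma \ref{lemThree} gives $|g^{-1}\hat g|_G\lesssim n$.

Now let $r\geq 4$, so that $c\geq 2$. By Lemma \ref{lemNormalise} we may assume that $G$ is normalised. Put $H_j=H\cap\gamma_j(N)$. The quotient $H_j/H_{j+1}$ embeds in the free abelian group $\gamma_j(N)/\gamma_{j+1}(N)$. For $1\leq j\leq c$ choose elements $z_{j,1},z_{j,2},\ldots\in G\cap\gamma_j(D)$ that map to a basis of it.

Let $g\in G$ with $|g|_D\leq n$. We claim that $gL$ contains an element
\[
\hat g=\prod_{j=1}^c\prod_l z_{j,l}^{M_{j,l}}\qquad\text{with}\qquad|M_{j,l}|\lesssim n^j .
\]
Suppose that the factors with first index less than $j$ have been removed, leaving an element of $H_j$ of length $\lesssim n$ in $N$. Its coordinates $M_{j,l}$ in $H_j/H_{j+1}$ are $\lesssim n^j$ in absolute value, by Lemma \ref{lemCarnot}(3). By Lemma \ref{lemCarnot}(4) the powers $z_{j,l}^{M_{j,l}}$ have length $\lesssim n$ in $N$. Removing them leaves an element of $H_{j+1}$ of length $\lesssim n$ in $N$, and the claim follows by induction.

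Clearly $|\hat g|_G\lesssim n^c$. Each coordinate of $g^{-1}\hat g\in L$ has the form considered in Corollary \ref{corKernel}. The word $u$ comes from $g^{-1}$ and the factors with $j=1$, and the $y_l$ are the coordinates of the $z_{j,l}$ with $j\geq 2$. Thus $\ell\lesssim n$ and $M\lesssim n^c$. We conclude that $|g^{-1}\hat g|_G\lesssim n\log n+n^c\lesssim n^c$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thmA}]
Take $\pi$ and $\psi$ as in Lemma \ref{lemReduce}. If $s\leq 2$, then $\pi(G)$ has finite index in $D'$. Otherwise Theorem \ref{thmVSP} applies to it. In both cases, for $g\in G$ with $|g|_D\leq n$ there is $\hat g\in G$ with $\pi(\hat g)=\pi(g)$ and $|\hat g|_G\lesssim n^{r-2}$. The map $\psi$ embeds $\ker\pi$ in $A$, where it is undistorted. Hence $|g^{-1}\hat g|_G\lesssim|\psi(g^{-1}\hat g)|_A\lesssim n^{r-2}$.
\end{proof}

It remains to construct the examples. The whole product realises both the case $r=3$ of Theorem \ref{thmA} and the value $\alpha=1$ in Theorem \ref{thmB}. So let $r=c+2\geq 4$, let $F$ be free on $a,b$ and let $D=F^r$. As in \cite[Section 4]{BHMS}, consider
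\[
z_1=(a,\dots,a),\quad z_2=(b,\dots,b),\quad z_3=(a,a^2,\dots,a^r),\quad z_4=(b,b^2,\dots,b^r).
\]
For $j\geq 2$ let $\omega_j=[a,\dots,a,b]$, with $j$ entries. Define
\[
G_r=\langle z_1,z_2,z_3,z_4,\iota_1(\omega_c),L\rangle,\qquad
G_r'=\langle z_1,z_2,z_3\,\iota_1(\omega_{c-1}),z_4,L\rangle ,
\]
where the second group is only considered for $c\geq 3$.

Both groups are full and subdirect. Their images in the abelianisation of any pair of factors have finite index. A subgroup of a finitely generated nilpotent group has finite index as soon as its image in the abelianisation does. Since both groups contain $L$, they are therefore VSP. So they are normalised and finitely presented.

Let $\mathfrak f=\mathfrak f_1\oplus\dots\oplus\mathfrak f_c$ be the rational Mal'cev Lie algebra of $F/\gamma_{c+1}(F)$. It is free nilpotent on $\mathsf a=\log a$ and $\mathsf b=\log b$. The Lie algebra of $N$ is $\mathfrak n=\mathfrak f\otimes\QQ^r$. We view $\QQ^r$ as the algebra of functions on $\{1,\dots,r\}$. Let $\tau$ be the function $i\mapsto i$, let $\delta$ be the indicator function of $1$, and let $P_j$ be the space of polynomial functions of degree at most $j$. Then
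\[
\mathfrak p=\bigoplus_{j=1}^c\mathfrak f_j\otimes P_j
\]
is a subalgebra. It contains the logarithms $\mathsf a\otimes1$, $\mathsf b\otimes1$, $\mathsf a\otimes\tau$, $\mathsf b\otimes\tau$ of $z_1,\dots,z_4$. Put $Z=\mathrm{ad}(\mathsf a)^{c-1}(\mathsf b)$, a non-zero element of $\mathfrak f_c$. A non-zero polynomial of degree at most $c=r-2$ cannot vanish at $r-1$ points. Hence $\delta\notin P_c$ and
\begin{equation}\label{eqZ}
Z\otimes\delta\notin\mathfrak p .
\end{equation}

\begin{lemma}\label{lemChi}
There is a homomorphism $\chi\colon G_r\to\QQ$ that vanishes on $L$ and takes the value $n^c$ on
\[
x_n=\iota_1([a^n,\dots,a^n,b^n])\in G_r\qquad(c\text{ entries}).
\]
In particular $\Dist_{G_r}^D(n)\succcurlyeq n^{r-2}$.
\end{lemma}

\begin{proof}
The element $Z\otimes\delta$ is central and is the logarithm of $\iota_1(\omega_c)$. By \eqref{eqZ}, $\mathfrak p\oplus\QQ(Z\otimes\delta)$ is a direct sum of Lie algebras, and it contains the Lie algebra of $G_r/L$. Projection to the second summand induces $\chi$. Modulo $L$ we have $x_n=\iota_1(\omega_c)^{n^c}$, so $x_n\in G_r$ and $\chi(x_n)=n^c$. Finally, $|x_n|_D\lesssim n$, while $|\chi(g)|\lesssim|g|_{G_r}$ for all $g\in G_r$.
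\end{proof}

This completes the proof of Theorem \ref{thmA}. The next lemma completes that of Theorem \ref{thmB}.

\begin{lemma}
For $c\geq 3$ the exponent of $G_r'$ in Theorem \ref{thmExplicit} is $\alpha=c/2$.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak h$ of $G'_r/L$ is generated by $\mathsf a\otimes1$, $\mathsf b\otimes1$, $\mathsf b\otimes\tau$ and $\mathsf a\otimes\tau+Y\otimes\delta$. Here $Y=\log(a\,\omega_{c-1})-\mathsf a$ lies in $\mathrm{ad}(\mathsf a)^{c-2}(\mathsf b)+\mathfrak f_c$. These four generators are linearly independent modulo $[\mathfrak n,\mathfrak n]$. So every element of $\mathfrak h$ with $\nu_{\mathfrak h}=1$ has $\nu_{\mathfrak n}=1$, and Theorem \ref{thmOsin} gives $\alpha\leq c/2$.

In a bracket of three or more generators, every term involving $Y$ has degree greater than $c$ and vanishes. Thus $\gamma_3(\mathfrak h)\leq\mathfrak p$. On the other hand
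\[
[\mathsf a\otimes1,\ \mathsf a\otimes\tau+Y\otimes\delta]=Z\otimes\delta .
\]
By \eqref{eqZ} this element has $\nu_{\mathfrak h}=2$ and $\nu_{\mathfrak n}=c$. Hence $\alpha\geq c/2$.
\end{proof}

\section{Proof of Theorem \ref{thmC}}

As in the solution of the conjugacy problem in \cite{BHMS}, we first find a conjugator in the ambient product and then correct it by an element of a centraliser. Two lemmas control the size of the correction.

\begin{lemma}\label{lemCentraliser}
Let $\Gamma$ be a limit group. For $n\geq 1$, the centraliser $C(u)$ of an element $u$ of length at most $n$ is generated by a bounded number of elements of length $\lesssim n$.
\end{lemma}

\begin{proof}
The case $u=1$ is clear, so let $u\neq 1$. Write $\|g\|$ for the translation length of $g$ on the space in (L3). We use standard facts from \cite[Chapters II.6 and II.7]{BH}. We have $\|g\|\lesssim|g|_\Gamma$ and $\|g^m\|=|m|\,\|g\|$. By cocompactness every $g$ is conjugate to an element of length $\lesssim\|g\|+1$. In particular $\|g\|$ is bounded away from zero for $g\neq 1$.

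We claim that $u$ has a conjugate $u'$ of length $\lesssim n$ whose centraliser is generated by boundedly many elements of length $\lesssim n$. Suppose that $C(u)=\langle z\rangle$ and $u=z^m$. Choose a conjugate $z'$ of $z$ of length $\lesssim\|z\|$ and put $u'=z'^m$. Then $C(u')=\langle z'\rangle$, and $|u'|_\Gamma\lesssim|m|\,\|z\|=\|u\|\lesssim n$. If $C(u)$ is not cyclic, then by (L2) we can choose $u'$ so that $C(u')$ is one of finitely many fixed abelian subgroups. By the flat torus theorem $\|\cdot\|$ restricts to a norm on each of them, so again $|u'|_\Gamma\lesssim\|u\|\lesssim n$.

By (L4), an element of length $\lesssim n$ conjugates $u'$ to $u$. It conjugates $C(u')$ to $C(u)$.
\end{proof}

The second lemma is a quantitative form of the solution of the coset intersection problem in nilpotent groups; compare \cite{MMO}.

\begin{lemma}\label{lemCoset}
Let $Q$ be a finitely generated virtually nilpotent group, let $H\leq Q$ and let $s\geq 1$. There is a polynomial $f$ with the following property. Suppose that $x,q_1,\dots,q_s\in Q$ have length at most $n$, and that $x\langle q_1,\dots,q_s\rangle$ meets $H$. Then $xW\in H$ for some word $W$ in the $q_l^{\pm1}$ of length at most $f(n)$.
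\end{lemma}

\begin{proof}
Let $Q_1\leq Q$ be a finite index nilpotent subgroup, of class $e$ say. The group $H$ is a finite union of cosets $h(H\cap Q_1)$. Replacing $x$ by $h^{-1}x$ for one of these $h$, we may assume that $H\leq Q_1$. Refining the subnormal series $H\gamma_l(Q_1)$, we get a chain
\[
Q=Q_0\geq Q_1\geq\dots\geq Q_m=H
\]
in which each $Q_{j+1}$ either has finite index in $Q_j$, or is the kernel of a homomorphism $\xi\colon Q_j\to\ZZ$. The second case only occurs for $j\geq 1$.

Put $K=\langle q_1,\dots,q_s\rangle$ and $K_j=K\cap Q_j$. Call an element of $K$ \emph{short} if it is a word in the $q_l^{\pm1}$ of length polynomial in $n$, where the polynomial may depend on $j$. We prove by induction that $K_j$ is generated by boundedly many short elements, and that $xk_j\in Q_j$ for some short $k_j\in K$. This is clear for $j=0$, and the case $j=m$ is the lemma. In the inductive step note that $xk_jK_j=xK\cap Q_j$ meets $H$, and hence meets $Q_{j+1}$.

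If $Q_{j+1}$ has finite index in $Q_j$, consider the action of $K_j$ on $Q_j/Q_{j+1}$. Both a suitable $k_j^{-1}k_{j+1}$ and the Schreier generators of $K_{j+1}$ are words of bounded length in the generators of $K_j$.

Now suppose that $Q_{j+1}=\ker\xi$. If $\xi(K_j)=0$, then $K_{j+1}=K_j$ and we can take $k_{j+1}=k_j$. So assume that $\xi(K_j)\neq 0$. Since $Q_j$ is polynomially distorted in $Q$, the values of $\xi$ on $xk_j$ and on the generators of $K_j$ are polynomially bounded. B\'ezout's identity therefore provides a short $t\in K_j$ such that $\xi(t)$ generates $\xi(K_j)$. We take $k_{j+1}=k_jt^{-\xi(xk_j)/\xi(t)}$.

For each generator $y$ of $K_j$ put $y_0=yt^{-\xi(y)/\xi(t)}$ and $y_{l+1}=[t,y_l]$, so that $y_e=1$. Let $M\leq K_{j+1}$ be generated by all the $y_l$ with $l<e$. These are boundedly many short elements. We have $tMt^{-1}\leq M$, and equality holds because $Q$ satisfies the maximal condition on subgroups. Hence $K_j=M\langle t\rangle$, and so $M=K_{j+1}$.
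\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $G$ be finitely presented and residually free. Embed it in a product of limit groups and take $\pi,\psi$ as in Lemma \ref{lemReduce}. If $u,v$ are conjugate in $G$, then $\psi(u)=\psi(v)$. So any element of $G$ whose image conjugates $\pi(u)$ to $\pi(v)$ conjugates $u$ to $v$. Thus $\CL_G\preccurlyeq\CL_{\pi(G)}$, and we may assume that $G$ is subdirect and VSP in a product $D$ of limit groups. By (L4) we may also assume that there are at least two factors.

Apply Lemma \ref{lemNormalise} and replace each $\Lambda_i$ by its normal core. This gives a normal subgroup $L$ of $D$ such that $L\leq G$ and $Q=D/L$ is virtually nilpotent.

Let $u,v$ be conjugate in $G$ and of length at most $n$. By (L4) there is $x\in D$ with $xux^{-1}=v$ and $|x|_D\lesssim n$. The set of all such conjugators in $D$ is $xC_D(u)$, and it meets $G$. By Lemma \ref{lemCentraliser}, applied in each factor, $C_D(u)$ is generated by boundedly many elements of length $\lesssim n$. Lemma \ref{lemCoset}, with $H=G/L$, yields a word $W$ of polynomial length in these generators such that the image of $xW$ lies in $H$. Since $L\leq G$, we have $xW\in G$. This element conjugates $u$ to $v$ and has polynomial length in $D$. By Theorem \ref{thmA}, or because $G$ has finite index when there are two factors, it has polynomial length in $G$.

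For the lower bound we use the group $G_r$ and the notation of Lemma \ref{lemChi}. Take $d$ and $\varphi$ as in Section 3, for the first factor. Fix a non-trivial element $u_0\in\varphi(\gamma_{c+1}(F))$ and put $u=(u_0,\dots,u_0)\in G_r$. The centraliser of $u_0$ in $F$ is generated by a root of $u_0$. This root lies in $\gamma_{c+1}(F)$, because $F/\gamma_{c+1}(F)$ is torsion-free. Hence $\chi$ vanishes on the centraliser of $u$ in $G_r$.

Let $n$ be a multiple of $d$ and consider
\[
v_n=x_nux_n^{-1}=\iota_1([u_0,a^n,\dots,a^n,b^n])^{-1}\,u .
\]
The commutator has $c+1=r-1$ entries, all in $\varphi(F)$. So $|v_n|_{G_r}\lesssim n$ by Lemma \ref{lemShort}(1). Every $g\in G_r$ with $gug^{-1}=v_n$ satisfies $\chi(g)=\chi(x_n)=n^c$, and therefore $n^c\lesssim|g|_{G_r}$. This shows that $\CL_{G_r}(n)\succcurlyeq n^{r-2}$.
\end{proof}

\begin{remark}
The upper bound in Theorem \ref{thmC} uses limit groups only through Lemma \ref{lemReduce}, (L4) and Lemma \ref{lemCentraliser}, since Theorem \ref{thmVSP} holds for arbitrary finitely generated factors. The proof therefore applies to every VSP subgroup of a product of finitely generated groups in which conjugator length is polynomially bounded and centralisers have generating sets of bounded size and polynomial length.
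\end{remark}

\end{document}
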